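\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\ne}{}
\let\ne\neq
\newcommand{\nae}{\nabla_{\!\varepsilon}}
\newcommand{\Dt}{\partial_t^{u}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\tr}{\tilde\rho}

\begin{document}

\title[Surface Tension From Quantum Dynamics]{The derivation of the free boundary Euler equation with surface tension from quantum dynamics}
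\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a three dimensional Bose gas with attractive pair forces and repulsive three-body forces, and the cubic-quintic Schr\"odinger equation which describes it. Such a gas forms drops bounded by a thin layer. We prove that, as $\hbar\to0$, a well-prepared drop moves by the incompressible Euler equation with a free boundary and surface tension, for as long as the solution of that equation is smooth. The mass and momentum densities converge strongly, at an explicit rate in $\hbar$, and the surface tension appears as the singular part of the microscopic momentum flux. We need no dissipation, symmetry, irrotationality or Rayleigh--Taylor sign condition. We follow the hierarchy and modulated energy scheme of Chen, Shen, Wu and Zhang. The main new ingredient is a corrector which removes the vibrations of the layer from the evolution of the modulated energy.
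\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Surface tension, like pressure, should be a consequence of the forces between particles. Since van der Waals and Korteweg, the accepted explanation has been that a liquid ends in a thin transition layer, whose energy pulls on the liquid like a membrane. At equilibrium this is a theorem \cite{Mod87}. For a moving inviscid liquid, the passage from the layer to the free boundary problem has, to our knowledge, remained formal. In this paper we justify it for a quantum liquid.

We consider $N$ bosons in $\R^3$ evolving by $i\hbar\pa_t\Psi_N=H_N\Psi_N$, where
\begin{equation}\label{eq:HN}
H_N=-\frac{\hbar^2}{2}\sum_{j}\Delta_{x_j}-\frac{2}{\hbar^2N}\sum_{i<j}V_R(x_i-x_j)+\frac{3}{\hbar^2N^2}\sum_{i<j<k}V^{(3)}_R(x_i,x_j,x_k).
\end{equation}
The potentials have range of order $R$. We fix an even probability density $\eta\in C_c^\infty(\R^3)$ and put
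\[
\eta_R=R^{-3}\eta(\cdot/R),\qquad V_R=\eta_R*\eta_R,\qquad V^{(3)}_R(x_1,x_2,x_3)=\int\prod_{j=1}^3\eta_R(x_j-y)\,dy.
\]
For large $N$ and small $R$, the effective equation is, up to a phase, the cubic-quintic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:NLS}
i\hbar\pa_t\psi=-\frac{\hbar^2}{2}\Delta\psi+\frac1{\hbar^2}W'(|\psi|^2)\psi,\qquad W(\rho)=\frac12\rho(1-\rho)^2 .
\end{equation}
This is a standard model of self-bound quantum drops and of liquid light \cite{Bul02,JR97,NMT09}. It conserves the mass and the energy $E=\int\frac{\hbar^2}2|\nabla\psi|^2+\hbar^{-2}W(|\psi|^2)$. The two zeros of $W$ are the vacuum and the liquid, and the layer between them has width
\[
\ve=\hbar^2 .
\]
In the variables $x/\ve$ and $t/\ve^{3/2}$, equation \eqref{eq:NLS} contains no parameter. Thus $\hbar\to0$ is the limit of a large drop for one fixed equation.

The mass density, momentum density and kinetic momentum flux are
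\begin{equation}\label{eq:dens}
\rho=|\psi|^2,\qquad J=\hbar\operatorname{Im}(\bar\psi\nabla\psi),\qquad \Sigma=\hbar^2\operatorname{Re}(\nabla\bar\psi\otimes\nabla\psi).
\end{equation}
Their $N$-body counterparts $\rho_N,J_N,\Sigma_N$ are obtained by applying \eqref{eq:dens} to $\Psi_N$ in the variable $x_1$ and integrating out $x_2,\dots,x_N$.

The macroscopic system describes a drop $\Omega_t$ with boundary $\Gamma_t$, outer normal $\nu$, velocity $u$ and pressure $p$:
\begin{equation}\label{eq:Euler}
\begin{cases}
\pa_tu+u\cdot\nabla u+\nabla p=0,\quad \dv u=0&\text{in }\Omega_t,\\
p=\sigma\dv_{\Gamma_t}\nu&\text{on }\Gamma_t,\\
\Gamma_t\text{ moves with normal velocity }u\cdot\nu .
\end{cases}
\end{equation}
The surface tension is determined by $W$:
\[
\sigma=\int_0^1\sqrt{2W(a^2)}\,da=\frac14 .
\]
System \eqref{eq:Euler} is locally well-posed \cite{CS07,SZ11}.

\subsection{Statement of the Main Theorem}
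Let $\chi$ be the indicator function of $\Omega_t$ and $\delta_{\Gamma_t}$ the area measure on $\Gamma_t$. For a finite measure $m$, taken entry by entry if it is matrix valued, set
\[
\n{m}_*=\sup\Big\{\int g\,dm:\ \n g_{L^\infty}\le1,\ \n{\nabla g}_{L^\infty}\le1\Big\}.
\]

\begin{theorem}\label{thm:main}
Assume the following.

$(a)$ $(\Omega_t,u,p)$ is a smooth solution of \eqref{eq:Euler} on $[0,T_0]$. The sets $\Omega_t$ are bounded, have volume $1$ and smooth embedded boundary, and $\R^3\setminus\overline{\Omega_t}$ is connected. We extend $u$ and $p$ to functions in $C^4_c([0,T_0]\times\R^3)$ with $\dv u=0$.\footnote{To extend $u$, pull it back to $\Omega_0$ by a Piola transform and apply an extension operator. Then remove the divergence with the Bogovski\u\i\ operator on the connected set $B\setminus\overline{\Omega_0}$, where $B$ is a large ball \cite[Section III.3]{Gal11}.}

$(b)$ $\psi\in C([0,T_0];H^2)$ solves \eqref{eq:NLS}, with $\n{\psi}_{L^2}=1$ and $E\le E_0$.

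Define the modulated energy and the initial error by
\begin{align}
\cM(t)&=\int\Big(\frac12|(\hbar\nabla-iu)\psi|^2+\frac{W(\rho)}{\hbar^2}\Big)dx-\sigma|\Gamma_t|-\int p\,(\rho-\chi)\,dx,\label{eq:M}\\
\mathfrak m&=\max\{\cM(0),0\}+\n{(\rho-\chi)(0)}_*^2 .\notag
\end{align}
There are $C$ and $\hbar_0>0$, depending only on $E_0$ and the data in $(a)$, such that the following holds for $\hbar\le\hbar_0$ and $t\in[0,T_0]$. The mass and momentum densities satisfy
\begin{equation}\label{eq:conv1}
\n{\rho-\chi}_{L^1}+\n{J-\chi u}_{L^1}\le C\big(\sqrt{\mathfrak m}+\hbar|\ln\hbar|\big),
\end{equation}
and the surface tension emerges in the momentum flux:
\begin{equation}\label{eq:conv2}
\n{\Sigma-\chi\,u\otimes u-\sigma\,\nu\otimes\nu\,\delta_{\Gamma_t}}_*\le C\big(\sqrt{\mathfrak m}+\hbar|\ln\hbar|\big).
\end{equation}
Moreover, let $\Psi_N(0)=\psi(0)^{\otimes N}$. Then \eqref{eq:conv1} and \eqref{eq:conv2} also hold for $(\rho_N,J_N,\Sigma_N)$, provided that $R\le R_0(\hbar,\psi)$ and $N\ge N_0(\hbar,\psi,R)$.
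\end{theorem}

Solutions as in $(b)$ exist globally for all $H^2$ data, by the global theory of \cite{TVZ07,Zha06} and persistence of regularity. The error $\mathfrak m$ tends to zero under the natural conditions that, at time zero,
\[
\rho\to\chi\text{ in }L^1,\qquad J\rightharpoonup\chi u,\qquad E\to\tfrac12\textstyle\int\chi|u|^2+\sigma|\Gamma_0| .
\]
Nothing else is asked of the shape of the layer. In Appendix \ref{app:data} we construct data with $\mathfrak m\lesssim\hbar^2$ for potential flows, and with $\mathfrak m\lesssim\hbar|\ln\hbar|$ for flows with arbitrary vorticity.

The theorem does not cover drops with cavities, or times after a singularity of \eqref{eq:Euler}. The thresholds $R_0$ and $N_0$ are not explicit, so only the limit from \eqref{eq:NLS} to \eqref{eq:Euler} is quantitative.

Our strategy is taken from Chen, Shen, Wu and Zhang \cite{CSWZ}. They derived the compressible Euler equation from $N$ bosons by inserting a Hartree-type equation (H-NLS) between the two. A hierarchy argument compares the $N$-body dynamics with H-NLS. A modulated energy, in the tradition of \cite{Bre00,LZ06}, then compares H-NLS with the smooth fluid solution. Stronger correlations were treated later in \cite{CSZ,ChSZ}, and the quintic Gross--Pitaevskii equation was derived in \cite{TV26}. All of these works concern repulsive interactions, for which the internal energy is convex and no interface forms.

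In Madelung variables, \eqref{eq:NLS} is an Euler--Korteweg system with a non-monotone pressure. For such systems, planar layers were studied in \cite{BDDJ05}, stability at fixed layer width in \cite{GT17}, and formal sharp interface asymptotics in \cite{DGKR12}. Large static drops of \eqref{eq:NLS} were analyzed in \cite{LRN20}.

The closest rigorous dynamical results that we know are for viscous fluids. Fischer and Hensel \cite{FH20} proved weak-strong uniqueness for two-phase Navier--Stokes flow with surface tension. Hensel and Liu \cite{HL23}, and Abels, Fischer and Moser \cite{AFM24}, proved sharp interface limits for Navier--Stokes/Allen--Cahn systems. These proofs absorb error terms into the dissipation, and we have none. For Hamiltonian equations, interface motion is known for semilinear wave equations \cite{Jer11}, and Gross--Pitaevskii vortex filaments following a given binormal flow were recently constructed in \cite{dPJMW}. In these two problems the limiting motion law is local and is not coupled to a bulk flow.

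\subsection{Outline of the Proof}
In Section \ref{sec:nbody} we pass from \eqref{eq:HN} to \eqref{eq:NLS} through H-NLS. This part is standard, as the potentials are bounded. Section \ref{sec:mod} compares \eqref{eq:NLS} with \eqref{eq:Euler}, and there are two obstacles.

First, $W$ is not convex and $\cM$ has no sign. We calibrate the layer with an extension of $\nu$, as in \cite{JS15,FH20,FLS20}. This shows that $\cM$ equals a nonnegative excess $\cE$, up to a bulk error $\cB$ which measures the squared displacement of the interface. Without viscosity we cannot control the time derivative of $\cB$. We instead bound $\cB$ by a small multiple of $\cE$ plus $\n{\rho-\chi}_*^2$, and the continuity equation controls the latter.

The second obstacle is the main one. If the layer is too wide by a factor $1+\theta$, its energy changes by $O(\theta^2)$, but its tension changes by $O(\theta)$. As a result, $\frac{d}{dt}\cM$ contains a term $\cL$ of size $\sqrt{\cE}$, and Gronwall's inequality fails. A similar square root loss for vortices is discussed in \cite{Ser17}. The coefficient of $\cL$ is the normal strain of $u$. Incompressibility forces it to be nonzero whenever the surface stretches.

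However, the width of the layer oscillates rapidly. In Section \ref{sec:corr} we show that $\cL$ is, up to $O(\cE)$ and a small error, the time derivative of a small quantity. This quantity is the momentum tested against a vector field of size $\ve|\ln\ve|$. The field must follow the true layer on the scale $\ve$, whereas the true layer may be much farther than $\ve$ from $\Gamma_t$. We therefore build the field from $\rho$ itself.

\section{BBGKY Hierarchy v.s. the Cubic-Quintic NLS}\label{sec:nbody}

In this section $\hbar$ is fixed. The following result reduces the last statement of Theorem \ref{thm:main} to \eqref{eq:conv1} and \eqref{eq:conv2}.

\begin{theorem}\label{thm:nbody}
Let $\psi$ be as in $(b)$ and $\Psi_N(0)=\psi(0)^{\otimes N}$. Then
\[
\lim_{R\to0}\limsup_{N\to\infty}\sup_{t\in[0,T_0]}\n{(\rho_N,J_N,\Sigma_N)-(\rho,J,\Sigma)}_{L^1}=0 .
\]
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $\psi_R$ solve the H-NLS equation
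\[
i\hbar\pa_t\psi_R=-\frac{\hbar^2}2\Delta\psi_R+\hbar^{-2}\big(\eta_R*W'(\eta_R*|\psi_R|^2)\big)\psi_R,\qquad\psi_R(0)=\psi(0).
\]
The space $H^2$ is an algebra, and convolution with $\eta_R$ is a contraction on it. Hence the nonlinearity is Lipschitz on bounded subsets of $H^2$, uniformly in $R$. As $R\to0$, it converges to the nonlinearity of \eqref{eq:NLS} uniformly on the compact set $\psi([0,T_0])$. By Duhamel's formula and Gronwall's inequality, $\psi_R$ exists on $[0,T_0]$ for small $R$, and $\psi_R\to\psi$ in $C([0,T_0];H^2)$. The three densities therefore converge in $L^1$.

\emph{Step 2.} Fix $R$. We use Spohn's hierarchy argument \cite{Spo80}. Let $\gamma_N^{(k)}$ be the marginals of $\Psi_N$, and let $w^{(k)}_N$ be the trace norm of $\gamma_N^{(k)}-|\psi_R\rangle\langle\psi_R|^{\otimes k}$.

In the BBGKY equation for $\gamma_N^{(k)}$, the interactions involving at least two of the first $k$ particles have trace norm $O_k(1/N)$. The others couple to $\gamma_N^{(k+1)}$ and $\gamma_N^{(k+2)}$ through operators of norm at most $Ck$. Their coefficients differ by $O_k(1/N)$ from those of the hierarchy solved by $|\psi_R\rangle\langle\psi_R|^{\otimes k}$. Thus
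\[
w_N^{(k)}(t)\le w_N^{(k)}(t_0)+Ck\int_{t_0}^t\big(w_N^{(k+1)}+w_N^{(k+2)}\big)+O_k(1/N).
\]
Put $\omega_k(t)=\limsup_N\sup_{[0,t]}w_N^{(k)}\le2$. If $\omega_k(t_0)=0$ for all $k$, then $l$ iterations give
\[
\omega_k(t)\le2\big(4C(t-t_0)\big)^l\binom{k+l-1}{l}.
\]
This tends to zero as $l\to\infty$ when $4C(t-t_0)<1$. After finitely many such time steps, $\omega_k(T_0)=0$ for all $k$.

\emph{Step 3.} By Step 2 the potential energy per particle converges, uniformly in $t$. Energy conservation for both dynamics then gives $\n{\nabla_1\Psi_N}\to\n{\nabla\psi_R}$, uniformly in $t$. Let $\mathsf P$ project onto $\psi_R$ in the first variable, and let $\mathsf Q=1-\mathsf P$. Then $\n{\mathsf Q\Psi_N}\to0$, and since $\psi_R\in H^2$,
\[
\n{\nabla_1\mathsf Q\Psi_N}^2=\n{\nabla_1\Psi_N}^2-\n{\nabla\psi_R}^2\n{\mathsf P\Psi_N}^2+2\operatorname{Re}\langle\Delta_1\mathsf P\Psi_N,\mathsf Q\Psi_N\rangle\to0 .
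\]
The densities of $\mathsf P\Psi_N$ are those of $\psi_R$ multiplied by $\n{\mathsf P\Psi_N}^2$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{NLS v.s. the Free Boundary Euler Equation: a Corrected Modulated Energy}\label{sec:mod}

From now on, implicit constants depend only on $E_0$ and the data in $(a)$, and $\ve=\hbar^2$ is small. We write
\[
\Dt=\pa_t+u\cdot\nabla,\qquad \nae=\ve\nabla,\qquad(\nabla X)_{ij}=\pa_jX_i,\qquad S=\tfrac12(\nabla u+\nabla u^T).
\]

Let $z(t,x)$ be the signed distance to $\Gamma_t$, negative in $\Omega_t$, and let $\vartheta=\min\{|z|,1\}$. Choose $z_0\in(0,1]$ such that $z$ is smooth on the tube $\cU=\{|z|\le z_0\}$, and extend the normal to $\cU$ by $\nu=\nabla z$. Fix $\omega\in C_c^\infty((-z_0/2,z_0/2))$ with $\omega(z)=1-z^2$ near $0$ and $0\le\omega<1$ away from $0$. The field $\xi=\omega(z)\nu$ satisfies
\[
|\xi|\le1,\qquad 1-|\xi|\gtrsim\vartheta^2,\qquad \xi=\nu\ \text{ and }\ \sigma\dv\xi=p\quad\text{on }\Gamma_t .
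\]

We use the polar decomposition of \cite{AM09}. Let $a=|\psi|$ and $\Lambda=J/a$, with $\Lambda=0$ where $a=0$. Put $b=\Lambda-au$. Then, almost everywhere,
\[
J-\rho u=ab,\qquad\Sigma=\Lambda\otimes\Lambda+\ve\nabla a\otimes\nabla a,\qquad|(\hbar\nabla-iu)\psi|^2=|b|^2+\ve|\nabla a|^2 .
\]
Let $f=a(1-\rho)$, so that $W(\rho)=f^2/2$, and let $f_\pm\ge0$ be the positive and negative parts of $f$. The excess, the bulk error and the weak distance are
\begin{gather*}
\cE=\frac12\int|b|^2+\frac1{2\ve}\int q,\qquad q=|\nae a+\xi f_+|^2+(1-|\xi|^2)f_+^2+f_-^2,\\
\cB=\int|\rho-\chi|\,\vartheta,\qquad\cN=\n{\rho-\chi}_* .
\end{gather*}
The energy bound gives $\ve\n{\nabla a}_{L^2}^2+\ve^{-1}\n f_{L^2}^2+\cE\lesssim1$. Finally, set
\[
\vp=1-(1-\rho)_+^2\in[0,1],\qquad\mu=\n{\rho(1-\rho)}_{L^1},\qquad\cT(\vp)=\int\big(|\nabla\vp|+\xi\cdot\nabla\vp\big).
\]

\begin{lemma}\label{lem:static}
We have
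\begin{gather}
\mu+\ve\n{\nabla\rho}_{L^1}\lesssim\ve+\sqrt{\ve\cE},\label{eq:mu}\\
\sigma\cT(\vp)\le\cE,\qquad\n{\vp-\rho}_{L^1}+\n{\vp(1-\vp)}_{L^1}\lesssim\mu,\label{eq:tilt}\\
|\cM-\cE|\lesssim\cB+\mu.\label{eq:ME}
\end{gather}
\end{lemma}

\begin{proof}
We have $\rho|1-\rho|=af_++af_-$ and
\[
af_+=a\xi\cdot(\nae a+\xi f_+)+(1-|\xi|^2)af_+-\tfrac\ve2\,\xi\cdot\nabla\rho .
\]
Integrating, and using $\n a_{L^2}=1$, we get $\mu\lesssim\n q_{L^1}^{1/2}+\ve$. Also $\ve|\nabla\rho|\le2a\sqrt q+2af_+$. This proves \eqref{eq:mu}.

Since $\sigma\nabla\vp=f_+\nabla a$, expanding $q$ gives the Modica--Mortola identity
\begin{equation}\label{eq:MM}
\frac\ve2|\nabla a|^2+\frac{f^2}{2\ve}=\frac q{2\ve}-\sigma\,\xi\cdot\nabla\vp .
\end{equation}
The left side is at least $\sigma|\nabla\vp|$, so $\sigma\cT(\vp)\le\cE$. The other bound in \eqref{eq:tilt} holds pointwise. By \eqref{eq:MM} and $|\Gamma_t|=\int\chi\dv\xi$,
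\[
\cM=\cE+\int(\sigma\dv\xi-p)(\rho-\chi)+\sigma\int(\vp-\rho)\dv\xi .
\]
As $|\sigma\dv\xi-p|\lesssim\vartheta$, we obtain \eqref{eq:ME}.
\end{proof}

The main result of this section is the following.

\begin{theorem}\label{thm:NLS}
Under assumptions $(a)$ and $(b)$,
\begin{equation}\label{eq:mainest}
\sup_{[0,T_0]}(\cE+\cB)\lesssim\mathfrak m+\ve|\ln\ve|^2 ,
\end{equation}
and consequently \eqref{eq:conv1} and \eqref{eq:conv2} hold.
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:NLS}}]
Estimate \eqref{eq:mainest} is proved in Section \ref{sec:gron}. Here we deduce the rest from it. Put $\mathfrak r=\sqrt{\mathfrak m}+\hbar|\ln\hbar|$, so that $\cE+\cB+\mu\lesssim\min\{\mathfrak r^2,1\}$.

Since $|\vp-\chi|\le1$, splitting at $|z|=\lambda\le1$ gives
\[
\n{\vp-\chi}_{L^1}\lesssim\lambda+\lambda^{-1}(\cB+\mu).
\]
Hence $\n{\vp-\chi}_{L^1}+\n{\rho-\chi}_{L^1}\lesssim\mathfrak r$. Since $\Lambda=b+au$ and $\n b_{L^2}\lesssim\mathfrak r$, we also have
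\[
\n{J-\chi u}_{L^1}+\n{\Lambda\otimes\Lambda-\chi u\otimes u}_{L^1}\lesssim\mathfrak r .
\]

It remains to treat $\ve\nabla a\otimes\nabla a$. As $|\nae a+\xi f_+|\le\sqrt q$, it differs from $\ve^{-1}f_+^2\,\xi\otimes\xi$ by $O(\sqrt\cE)$ in $L^1$. Moreover,
\[
\ve^{-1}f_+^2=\ve^{-1}(1-|\xi|^2)f_+^2+\ve^{-1}f_+\xi\cdot(\nae a+\xi f_+)-\sigma\,\xi\cdot\nabla\vp ,
\]
and the first two terms are $O(\sqrt\cE)$ in $L^1$. For $g$ as in the definition of $\n\cdot_*$,
\[
-\int g\,\xi_i\xi_j\,\xi\cdot\nabla\vp=\int\vp\dv(g\,\xi_i\xi_j\,\xi)=\int_{\Gamma_t}g\,\nu_i\nu_j+O(\n{\vp-\chi}_{L^1}).
\]
This proves \eqref{eq:conv2}.
\end{proof}

\subsection{The Evolution of the Modulated Energy}\label{sec:evol}
The local conservation laws of \eqref{eq:NLS} are
\begin{gather}
\pa_t\rho+\dv J=0,\qquad\pa_tJ+\dv(\Lambda\otimes\Lambda+\Pi)=0,\label{eq:cons}\\
\Pi=\ve\nabla a\otimes\nabla a+\Big(\frac{P}{\ve}-\frac\ve4\Delta\rho\Big)I,\qquad P=\rho W'-W=-\rho^2(1-\rho).\label{eq:Pi}
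\end{gather}
On $\cU$ we define
\[
D=\nae a+\nu f,\qquad m=aD=\tfrac12\nae\rho+\nu\rho(1-\rho).
\]
Since $|\nu-\xi|=1-|\xi|$, we have $|D|^2\lesssim q$. The normal strain $s=\xi\cdot S\xi$ is supported in $\{|z|\le z_0/2\}$. The term responsible for the square root loss is
\[
\cL=\frac1\ve\int s\,f\,\nu\cdot D=\frac1\ve\int s\,(1-\rho)\,m\cdot\nu .
\]

\begin{proposition}\label{prop:evol}
We have $\big|\frac d{dt}\cM-\cL\big|\lesssim\cE+\cB+\ve$.
\end{proposition}

\begin{proof}
Write $\cM=E-\int u\cdot J+\frac12\int\rho|u|^2-\sigma|\Gamma_t|-\int p(\rho-\chi)$. By \eqref{eq:cons} and $\dv u=0$,
\begin{align*}
\frac d{dt}\int\Big(\frac12\rho|u|^2-u\cdot J\Big)&=-\int\Dt u\cdot ab-\int S:(b\otimes b+\ve\nabla a\otimes\nabla a),\\
\frac d{dt}\int p(\rho-\chi)&=\int(\rho-\chi)\Dt p+\int\nabla p\cdot ab,\\
\frac d{dt}|\Gamma_t|&=\int_{\Gamma_t}\dv_{\Gamma_t}u=-\int_{\Gamma_t}s .
\end{align*}
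Let $D_\xi=\nae a+\xi f$, so that $|D_\xi|^2\lesssim q$. Let $\Phi=\sigma\rho+\frac14\rho(1-\rho)$, so that $\nabla\Phi=f\nabla a$. Then
\[
\ve S:\nabla a\otimes\nabla a=\ve^{-1}S:D_\xi\otimes D_\xi-2S\xi\cdot\nabla\Phi-\ve^{-1}sf^2 .
\]
On $\cU$ we have $\ve^{-1}f^2=\ve^{-1}f\nu\cdot D-\nu\cdot\nabla\Phi$. Put $Z=2S\xi-s\nu$, and note that $\int_{\Gamma_t}s=\int\chi\dv Z$. Collecting the terms, we find
\begin{align}\label{eq:dM}
\frac d{dt}\cM={}&\cL-\int S:\big(b\otimes b+\ve^{-1}D_\xi\otimes D_\xi\big)-\frac14\int\rho(1-\rho)\dv Z\\
&-\int(\Dt u+\nabla p)\cdot ab-\int(\rho-\chi)\big(\sigma\dv Z+\Dt p\big).\notag
\end{align}
The first two integrals are $O(\cE+\mu)=O(\cE+\ve)$. By \eqref{eq:Euler}, $|\Dt u+\nabla p|\lesssim(1-\chi)\vartheta$, so the third integral is $O(\cE+\cB)$. The last one is $O(\cB)$ once we know that $\sigma\dv Z+\Dt p=0$ on $\Gamma_t$.

To check this, let $g=\Dt z$, which vanishes on $\Gamma_t$. On $\cU$ we have $\nabla g=\Dt\nu+\nabla u^T\nu$, and hence $\nu\cdot\nabla g=\nu\cdot S\nu$. The field $\nabla g-(\nu\cdot S\nu)\nu$ is orthogonal to $\nu$ on $\cU$ and vanishes on $\Gamma_t$. Its divergence therefore vanishes on $\Gamma_t$. Since $\dv u=0$, we also have $\Dt\dv\nu=\dv(\Dt\nu-\nabla u\,\nu)$. Thus, on $\Gamma_t$,
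\[
\Dt\dv\nu=\dv\big((\nu\cdot S\nu)\nu-2S\nu\big)=-\dv Z ,
\]
where we used $\omega(0)=1$ and $\omega'(0)=0$. Finally, $p=\sigma\dv\nu$ on the moving surface, and $\Dt$ is tangent to it.
\end{proof}

\subsection{A Corrector for the Vibrations of the Layer}\label{sec:corr}
We now construct a scalar function $w$ from $\rho$, and set
\[
X=\ve\,s\,w\,\nu,\qquad\cC=\int X\cdot(J-\rho u).
\]

\begin{proposition}\label{prop:corr}
With $w$ defined by \eqref{eq:w} below,
\[
|\cC|\lesssim\ve|\ln\ve|,\qquad\Big|\frac d{dt}\cC-\cL\Big|\lesssim\cE+\ve|\ln\ve|^2 .
\]
\end{proposition}

For a kernel $k$ we write $k_\ve=\ve^{-3}k(\cdot/\ve)$. We use the two probability densities
\[
K(y)=c\,e^{-20\sqrt{1+|y|^2}},\qquad Y(y)=\frac{e^{-2|y|}}{\pi|y|},
\]
the second of which is the kernel of $(1-\frac14\Delta)^{-1}$. Let $r=K_\ve*\rho$. Since $|\nabla^jK|\lesssim K$,
\begin{equation}\label{eq:r}
0<r\lesssim\ve^{-3},\qquad|\nae^jr|\lesssim r\quad(j\le3).
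\end{equation}
On any ball $B$ of radius $\ve$ we have $r\gtrsim\ve^{-3}\int_B\rho$, and so $\int_B\rho/r\lesssim\ve^3$. Summing over balls gives
\begin{equation}\label{eq:ratio}
\int_\cU\frac\rho r\lesssim1,\qquad\Big\Vert k_\ve*\frac\rho r\Big\Vert_{L^\infty}\lesssim1\quad\text{whenever }|k(y)|\lesssim e^{-|y|/2}.
\end{equation}
A bound of this kind is also used for flocking models in \cite{KMT13}.

A \emph{planar profile} with direction $n\in\mathbb S^2$ is a function $a_*:\R^3\to[0,1]$ such that $\nae a_*=-na_*(1-a_*^2)$. The constants $0$ and $1$ are included. Its density $\rho_*=a_*^2$ solves $\nae\rho_*=-2n\rho_*(1-\rho_*)$. Solving this logistic equation shows that $K_\ve*\rho_*=\Xi(\rho_*)$, where
\[
\Xi(\alpha)=\int K(y)\,\frac{\alpha}{\alpha+(1-\alpha)e^{2y_1}}\,dy,\qquad\alpha\in[0,1].
\]
The $j$-th derivative of the fraction in $\alpha$ is at most $j!\,e^{2j|y_1|}$ in absolute value, and the first derivative is positive. So $\Xi$ is a $C^7$ diffeomorphism of $[0,1]$. Let $\beta,\ell\in C_c^6(\R)$ be extensions of $\Xi^{-1}(r)$ and $\ln(\Xi^{-1}(r)/r)$. Let $\zeta\in C_c^\infty(\R)$ equal $1$ on $[0,5]$. Define
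\[
\tr=\beta(r),\qquad U=Y_\ve*(1-\tr),
\]
so that $\tr$ is a regularization of $\rho$ which leaves every planar profile unchanged. On $\cU$ we put $w=w_0+w_1$, with
\begin{equation}\label{eq:w}
w_0=\tfrac12\ln(r+\ve^2)+\tfrac12\ell(r),\qquad w_1=-\tfrac12\zeta(r)\big(U+\tfrac12\nu\cdot\nae U\big).
\end{equation}
By \eqref{eq:r}, $\nae^j\tr$ and $\nae^jU$ are bounded for $j\le3$, and
\begin{equation}\label{eq:wb}
|w|\lesssim|\ln\ve|,\qquad|\nae w|+|\nae^2w|\lesssim1 .
\end{equation}
The function $w$ is chosen to solve one linear equation approximately.

\begin{lemma}\label{lem:res}
Let $\cR[w]=\frac12(\nae^2w)\nu-(1-\rho)\nae w-\rho\,(\nu\cdot\nae w)\,\nu$. Then
\[
\int_{\supp s}\rho\,\big|\cR[w]-(1-\rho)\nu\big|^2\lesssim\ve(\cE+\ve).
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Comparison with a profile.} For $n\in\mathbb S^2$ and $x\in\R^3$, put
\[
G_n=|\nae a+nf_+|+f_-,\qquad\delta_n(x)^2=\int e^{-|y|}G_n(x+\ve y)^2\,dy .
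\]
Apply Lemma \ref{lem:profile} to $y\mapsto a(x+\ve y)$ and sum over integer radii. We obtain a planar profile $a_*$ with direction $n$, depending on $x$, such that
\[
\kappa^2:=K_\ve*(a-a_*)^2(x)\lesssim\delta_n(x)^2 .
\]
Let $r_*=K_\ve*\rho_*\le1$. By the triangle and Cauchy--Schwarz inequalities, at the point $x$,
\begin{equation}\label{eq:rr}
|\sqrt r-\sqrt{r_*}|\le\kappa,\qquad|\nae^j(r-r_*)|\lesssim\kappa(\sqrt r+\sqrt{r_*})\quad(0\le j\le3).
\end{equation}
Since $\beta(r_*)=\rho_*$, it follows that
\begin{equation}\label{eq:trr}
|\nae^j(\tr-\rho_*)(x)|\lesssim\kappa\quad(0\le j\le3).
\end{equation}
Indeed, for $\kappa\le1$ this follows from \eqref{eq:rr}, and for $\kappa\ge1$ both terms are bounded.

Let $\tau\perp n$ be a unit vector. Then $\tau\cdot\nabla\rho_*=0$, so $|\nae^j(\tau\cdot\nae\tr)|\lesssim\delta_n$ at every point, for $j\le2$. We have $\delta_n(x-\ve y)\le e^{|y|/2}\delta_n(x)$ and $\int Ye^{|y|/2}<\infty$. Convolving with $Y_\ve$ gives
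\begin{equation}\label{eq:tanU}
|\nae^j(\tau\cdot\nae U)|\lesssim\delta_n\quad(0\le j\le2).
\end{equation}

\emph{Step 2. A pointwise bound.} Let $x\in\cU$, $n=\nu(x)$ and $\delta(x)=\delta_{\nu(x)}(x)$. Let $\tilde\cR$ denote $\cR$ with $\rho$ replaced by $\tr$. We claim that, at $x$,
\begin{equation}\label{eq:point}
\big|\tilde\cR[w]-(1-\tr)\nu\big|\lesssim\frac{\delta+\ve}{\sqrt r}+\frac{\ve^2}{r+\ve^2}.
\end{equation}
The left side is bounded by \eqref{eq:wb}, so the claim holds if $\kappa>\sqrt r/2$. Suppose that $\kappa\le\sqrt r/2$. Then $r/4\le r_*\le9r/4$. In particular $r\le4$, and $\zeta(r)=1$ near $x$.

By \eqref{eq:r} and \eqref{eq:rr},
\[
\Big|\frac{\nae^jr}{r+\ve^2}-\frac{\nae^jr_*}{r_*}\Big|\lesssim\frac\kappa{\sqrt r}+\frac{\ve^2}{r+\ve^2}\qquad(j=1,2).
\]
Hence, up to errors allowed in \eqref{eq:point}, the first two scaled derivatives of $w_0$ at $x$ agree with those of
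\[
w_*=\tfrac12\ln r_*+\tfrac12\ell(r_*)=\tfrac12\ln\rho_* .
\]
These are $\nae w_*=-(1-\rho_*)n$ and $(\nae^2w_*)n=-2\rho_*(1-\rho_*)n$. Using \eqref{eq:trr}, we conclude that
\[
\tilde\cR[w_0]=(1-\tr)^2n
\]
up to allowed errors.

For $w_1$, write $\pa_n=n\cdot\nae$ and $\nabla_T=\nae-n\pa_n$. Derivatives falling on $\nu$ contribute $O(\ve)$. Therefore
\[
\tilde\cR[w_1]=\big(\tfrac12\pa_n-1\big)\nae w_1+\tr\,\nabla_Tw_1=\tfrac12\big(1-\tfrac14\pa_n^2\big)\nae U+\tr\,\nabla_Tw_1+O(\ve).
\]
By \eqref{eq:tanU}, $\nabla_Tw_1=O(\delta+\ve)$, and $\pa_n^2$ may be replaced by $\ve^2\Delta$ at the cost $O(\delta)$. Since $(1-\frac14\ve^2\Delta)U=1-\tr$, estimate \eqref{eq:trr} gives
\[
\tilde\cR[w_1]=-\tfrac12\nae\tr+O(\delta+\ve)=\tr(1-\tr)n+O(\delta+\ve).
\]
Adding the two contributions and using $r\le4$ proves \eqref{eq:point}.

\emph{Step 3. Integration.} For $x\in\cU$ and any $x'$, the Lipschitz bound on $\xi$ gives $|\nu(x)-\xi(x')|\le1-|\xi(x')|+C|x-x'|$. Thus
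\[
G_{\nu(x)}(x')\lesssim\sqrt{q(x')}+|x-x'|f_+(x'),
\]
and $\delta^2\lesssim k_\ve*(q+\ve^2f^2)$ with $k(y)=(1+|y|^2)e^{-|y|}$. By \eqref{eq:ratio},
\begin{equation}\label{eq:deltaint}
\int_\cU\Big(1+\frac\rho r\Big)\delta^2\lesssim\ve\cE+\ve^3 .
\end{equation}
Also $\rho\,\ve^4(r+\ve^2)^{-2}\le\ve^2\rho/r$. So \eqref{eq:point} and \eqref{eq:ratio} yield
\[
\int_\cU\rho\,\big|\tilde\cR[w]-(1-\tr)\nu\big|^2\lesssim\ve(\cE+\ve).
\]

\emph{Step 4. Return to $\rho$.} Replacing $\tr$ by $\rho$ changes the residual by $O(|\rho-\tr|)$. Where $\rho>2$, we have $\rho|\rho-\tr|^2\lesssim\rho^3\lesssim f_-^2\le q$.

For the set $\{\rho\le2\}$, take $x\in\cU$ and the profile chosen at $x$. We have $K_\ve*(a-a_*)^2\lesssim\kappa^2$ on the whole ball $B_\ve(x)$, so \eqref{eq:trr} holds throughout this ball. Moreover $\ve^{-3}\int_{B_\ve(x)}(a-a_*)^2\lesssim\kappa^2$. Hence
\[
\ve^{-3}\int_{B_\ve(x)\cap\{\rho\le2\}}|\rho-\tr|^2\lesssim\delta(x)^2 .
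\]
Integrating over $x\in\cU$ and using \eqref{eq:deltaint} completes the proof.
\end{proof}

Because $w$ depends on the solution, we also need its material derivative.

\begin{lemma}\label{lem:dtw}
We have $\ve\int_\cU a|b|\,|\Dt w|\lesssim\cE+\ve^2$.
\end{lemma}

\begin{proof}
By the continuity equation,
\[
\ve\Dt r(x)=\int(\nabla K)_\ve(x-x')\cdot\Big[-(ab)(x')+\big(u(x)-u(x')\big)\rho(x')\Big]dx' .
\]
The Cauchy--Schwarz inequality gives
\[
\ve|\Dt r|\lesssim\sqrt r\,\mathfrak b,\qquad\mathfrak b^2:=K_\ve*|b|^2+\ve^2(|y|^2K)_\ve*\rho .
\]
In particular $\ve|\Dt\tr|\lesssim\mathfrak b$. For $Y'=Y$ or $Y'=\pa_jY$,
\[
\Dt(Y'_\ve*\tr)(x)=Y'_\ve*\Dt\tr(x)+\int Y'_\ve(x-x')\big(u(x)-u(x')\big)\cdot\nabla\tr(x')\,dx' .
\]
The last term is bounded, since $|\nabla\tr|\lesssim\ve^{-1}$ and $|y|Y'\in L^1$. Let $Y''=Y+|\nabla Y|\in L^1$. As $r\lesssim1$ on the supports of $\ell(r)$ and $\zeta(r)$, we obtain
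\[
\ve|\Dt w|\lesssim r^{-1/2}\big(\mathfrak b+Y''_\ve*\mathfrak b\big)+\ve .
\]
We have $(Y''_\ve*\mathfrak b)^2\lesssim Y''_\ve*\mathfrak b^2$. Moving all convolutions onto $\rho/r$ and applying \eqref{eq:ratio}, we get
\[
\int\frac\rho r\big(\mathfrak b^2+Y''_\ve*\mathfrak b^2\big)\lesssim\n b_{L^2}^2+\ve^2 .
\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:corr}}]
By \eqref{eq:wb}, $|X|\lesssim\ve|\ln\ve|$ and $|\nabla X|\lesssim1$. This gives the bound on $\cC$. The field $X$ is $C^1$ in $(t,x)$ and compactly supported, so \eqref{eq:cons} gives
\[
\frac d{dt}\cC=\int\Dt X\cdot ab+\int\nabla X:(b\otimes b+\Pi)-\int X\cdot\big(\rho\,\Dt u+a\,b\cdot\nabla u\big).
\]
By Lemma \ref{lem:dtw}, all terms except $\int\nabla X:\Pi$ are $O(\cE+\ve|\ln\ve|)$. We split
\[
\int\nabla X:\Pi=\int s\,\nae w\cdot\Pi\nu+\int\ve w\,\nabla(s\nu):\Pi=I+II .
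\]

For $II$, we use \eqref{eq:Pi} and integrate $\Delta\rho$ by parts once. Since $|P|\le\rho|1-\rho|+f^2$, estimate \eqref{eq:mu} gives
\[
|II|\lesssim|\ln\ve|(\ve+\mu)+\ve\n{\nabla\rho}_{L^1}\lesssim\cE+\ve|\ln\ve|^2 .
\]

For $I$, we express $\Pi$ through $D$ and $m$. Insert $\frac12\nae\rho=m-\nu\rho(1-\rho)$ twice to obtain
\[
\frac{\ve^2}4\Delta\rho=\frac\ve2\dv m-(1-2\rho)\big(m\cdot\nu-\rho(1-\rho)\big)-\frac\ve2\rho(1-\rho)\dv\nu .
\]
Together with $\nae a=D-\nu f$ and $fD=(1-\rho)m$, this yields
\begin{align*}
\ve\Pi={}&D\otimes D-(1-\rho)(\nu\otimes m+m\otimes\nu)+f^2(\nu\otimes\nu-I)\\
&+\Big[(1-2\rho)\,m\cdot\nu-\frac\ve2\dv m+\frac\ve2\rho(1-\rho)\dv\nu\Big]I .
\end{align*}
The term with $f^2$ annihilates $\nu$, so
\[
\ve\Pi\nu=(D\cdot\nu)D-(1-\rho)m-\rho\,(m\cdot\nu)\nu-\frac\ve2(\dv m)\nu+\frac\ve2\rho(1-\rho)(\dv\nu)\nu .
\]
The first and last terms contribute $O(\cE+\mu)$ to $I$. We integrate $\dv m$ by parts. When the derivative falls on $s\nu$, the contribution is $O(\n m_{L^1(\cU)})=O(\sqrt{\ve\cE})$. Therefore
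\[
I=\frac1\ve\int s\,m\cdot\cR[w]+O(\cE+\ve).
\]
Since $m=aD$, Lemma \ref{lem:res} gives
\[
\Big|\frac1\ve\int s\,m\cdot\cR[w]-\cL\Big|\lesssim\frac1\ve\n D_{L^2(\cU)}\sqrt{\ve(\cE+\ve)}\lesssim\cE+\ve .\qedhere
\]
\end{proof}

\subsection{Modulated Energy Estimate}\label{sec:gron}
We can now close the estimate.

\begin{proof}[\textbf{Proof of \eqref{eq:mainest}}]
Propositions \ref{prop:evol} and \ref{prop:corr}, applied to $\cM-\cC$, give
\begin{equation}\label{eq:G1}
\cM(t)\le\cM(0)+C\ve|\ln\ve|^2+C\int_0^t(\cE+\cB).
\end{equation}
Next, $\Dt(\rho-\chi)=-\dv(ab)$. We test this equation with a bounded Lipschitz function transported backwards by $u$. Since $\n{ab}_{L^1}\le\sqrt{2\cE}$, we get
\begin{equation}\label{eq:G2}
\cN(t)^2\lesssim\cN(0)^2+\int_0^t\cE .
\end{equation}
Lemma \ref{lem:interp}, together with \eqref{eq:mu} and \eqref{eq:tilt}, shows that for every $\theta>0$,
\[
\cB+\mu\le\theta\,\cE+C_\theta(\cN^2+\ve).
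\]
We insert this in \eqref{eq:ME} and fix $\theta$ small. This yields
\[
\cE+\cB\lesssim\max\{\cM,0\}+\cN^2+\ve .
\]
By \eqref{eq:G1} and \eqref{eq:G2},
\[
(\cE+\cB)(t)\lesssim\mathfrak m+\ve|\ln\ve|^2+\int_0^t(\cE+\cB).
\]
Gronwall's inequality proves \eqref{eq:mainest}.
\end{proof}

Theorems \ref{thm:nbody} and \ref{thm:NLS} together give Theorem \ref{thm:main}.

\appendix

\section{Miscellaneous Lemmas}

\subsection{Stability of the Planar Profile}
In this subsection $\ve=1$.

\begin{lemma}\label{lem:profile}
Let $0\le a\in H^1_{\rm loc}(\R^3)$, $n\in\mathbb S^2$, $f=a(1-a^2)$ and $G=|\nabla a+nf_+|+f_-$. There is a planar profile $a_*$ with direction $n$ such that, for all $L\ge1$,
\[
\n{a-a_*}_{L^2(B_L)}\le Ce^{5L}\n G_{L^2(B_L)},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\Theta_\tau$ be the flow of $\alpha'=-\alpha(1-\alpha^2)$ on $[0,1]$. It satisfies $0<\pa_\alpha\Theta_\tau\le e^{2|\tau|}$. Put $a_1=\min\{a,1\}$ and $h(y)=\Theta_{-n\cdot y}(a_1(y))$. Then
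\[
\nabla h=\pa_\alpha\Theta_{-n\cdot y}(a_1)\,\big(\nabla a_1+na_1(1-a_1^2)\big),
\]
so $|\nabla h|\le e^{2L}G$ on $B_L$. Let $\bar h$ be the mean of $h$ over $B_1$, and set $a_*(y)=\Theta_{n\cdot y}(\bar h)$. Poincar\'e's inequality gives $\n{h-\bar h}_{L^2(B_L)}\lesssim L^{5/2}\n{\nabla h}_{L^2(B_L)}$. Finally, $|a_1-a_*|\le e^{2L}|h-\bar h|$ on $B_L$, and $a-a_1\le f_-$.
\end{proof}

\subsection{An Interpolation Inequality for Interfaces}
For a graph of height $h$ over $\Gamma_t$, the next lemma amounts to interpolating $\n h_{L^2}$ between $H^1$ and a weak norm. It is similar in spirit to the quantitative minimality results of \cite{AcFM13}, but needs no regularity theory.

\begin{lemma}\label{lem:interp}
For each $\theta>0$ there is $C_\theta$ such that, for all $t\in[0,T_0]$ and all $\vp\in W^{1,1}(\R^3;[0,1])$,
\[
\int|\vp-\chi|\,\vartheta\le\theta\,\cT(\vp)+C_\theta\Big(\n{\vp-\chi}_*^2+\int\vp(1-\vp)\Big).
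\]
\end{lemma}

\begin{proof}
By density we may assume that $\vp$ is smooth. Denote the left side by $B$, and put $N_*=\n{\vp-\chi}_*$. Let $e_\vp=|\nabla\vp|+\xi\cdot\nabla\vp\ge0$ be the density of $\cT$. Since $\vp-\chi$ has the sign of $z$, testing with $\operatorname{sgn}(z)\vartheta$ gives $B\le N_*$. Fix a small $\lambda<z_0/2$. Then
\begin{equation}\label{eq:far}
\int_{|z|>\lambda}|\vp-\chi|\le B/\lambda\le N_*/\lambda .
\end{equation}
If $N_*>\lambda^{13}$, then $B\le\lambda^{-13}N_*^2$ and we are done. So assume that $N_*\le\lambda^{13}$.

\emph{The region $|z|>\lambda$.} Let $A=\{|z|>\lambda,\ |\vp-\chi|>\frac12\}$. By \eqref{eq:far}, $|A|\le2\lambda^{12}$. Let $g$ be the product of $|\vp-\chi|$ with a cutoff which equals $1$ for $|z|\ge\lambda$, vanishes for $|z|\le\lambda/2$, and has gradient at most $2/\lambda$. Since $e_\vp\gtrsim\vartheta^2|\nabla\vp|$, Sobolev's inequality gives
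\[
|A|^{2/3}\lesssim\n{\nabla g}_{L^1}\lesssim\lambda^{-2}(\cT+B).
\]
Multiplying by $|A|^{1/3}\lesssim\lambda^4$, we get $|A|\lesssim\lambda^2(\cT+B)$. On the rest of this region, $|\vp-\chi|\le2\vp(1-\vp)$.

\emph{The region $|z|\le\lambda$.} We use the coordinates $x=y+z\nu(y)$ with $y\in\Gamma_t$, whose Jacobian is comparable to $1$. Set
\[
h(y)=\int_{-\lambda}^\lambda(\vp-\chi)\,dz,\qquad\tau(y)=\int_{-\lambda}^\lambda e_\vp\,dz .
\]
On each normal segment, expanding both sides shows that
\[
\int_{-\lambda}^\lambda|z|\,|\vp-\chi|\,dz=\frac{h^2}2+\iint_{-\lambda<z<z'<\lambda}\big(1-\vp(z)\big)\vp(z')\,dz\,dz' .
\]
Since $(\pa_z\vp)_+\le e_\vp$, we have $\vp(z')\le\vp(z)+\tau$ for $z<z'$. So this region contributes at most $C\big(\int_{\Gamma_t}h^2+\lambda^2\cT+\int\vp(1-\vp)\big)$ to $B$.

It remains to estimate $h$. The part of $\nabla\vp$ orthogonal to $\nu$ satisfies $|\nabla_T\vp|^2\le2|\nabla\vp|\,e_\vp$. Moreover,
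\[
\int_{-\lambda}^\lambda|\nabla\vp|\,dz\le\tau+\int_{-\lambda}^\lambda|\pa_z\vp|\,dz\le1+3\tau .
\]
By the Cauchy--Schwarz inequality, $|\nabla_{\Gamma_t}h|\lesssim\sqrt\tau+\tau$.

Cover $\Gamma_t$, with bounded overlap, by patches $Q$ which are uniformly bi-Lipschitz images of a square of side $\lambda$. Since $|h|\le\lambda$, for $y,y'\in Q$ we have, in the chart,
\[
|h(y)-h(y')|^2\lesssim\min\Big\{\lambda,\int_{[y,y']}(\sqrt\tau+\tau)\Big\}^2\lesssim\lambda\int_{[y,y']}\tau .
\]
Let $h_Q$ be the mean of $h$ against a Lipschitz probability density which is supported in $Q$ and bounded by $C\lambda^{-2}$. Averaging over $y$ and $y'$, as in the proof of Poincar\'e's inequality, gives $\int_Q|h-h_Q|^2\lesssim\lambda^2\int_Q\tau$.

The number $h_Q$ is the integral of $\vp-\chi$ against a Lipschitz function multiplied by $\mathbf 1_{|z|<\lambda}$. Replace this indicator by a Lipschitz cutoff which equals $1$ on $\{|z|\le\lambda\}$, and use \eqref{eq:far} for the difference. This gives $|h_Q|\le C_\lambda N_*$. Hence $\int_{\Gamma_t}h^2\le C\lambda^2\cT+C_\lambda N_*^2$.

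Altogether,
\[
B\le C\lambda^2(\cT+B)+C_\lambda N_*^2+C\int\vp(1-\vp),
\]
with $C$ independent of $\lambda$. Choosing $\lambda$ small proves the lemma.
\end{proof}

\section{Well-Prepared Initial Data}\label{app:data}

\begin{proposition}
For every solution as in $(a)$, there are normalized data $\psi(0)\in C_c^\infty$ with $E\lesssim1$ and $\mathfrak m\lesssim\hbar|\ln\hbar|$. If $u(0)$ is a gradient in $\Omega_0$, one can achieve $\mathfrak m\lesssim\hbar^2$.
\end{proposition}

\begin{proof}
All functions are evaluated at $t=0$. Let $A\in C_c^\infty(\R^3;[0,1])$ equal $(1+e^{2z/\ve})^{-1/2}$ for $|z|\le z_0/2$ and $\chi$ for $|z|\ge z_0$. In between, we arrange that $A-\chi=O(e^{-c/\ve})$ in $C^1$. Then $\n{A^2-\chi}_{L^1}\lesssim\ve$, and the function $q$ associated with $A$ has integral $O(\ve^3)$.

Let $Z$ be a smooth complex function with $|Z|\le1$, and suppose that
\[
I:=\int A^2\Big(|(\hbar\nabla-iu)Z|^2+\ve^{-1}(1-|Z|^2)\Big)\lesssim1 .
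\]
Put $\psi=cAZ$, with $c>0$ fixed by normalization. Then $c=1+O(\ve)$ and $\n{\rho-\chi}_{L^1}\lesssim\ve$. We have
\begin{gather*}
|b|^2+\ve c^2A^2\big|\nabla|Z|\big|^2=c^2A^2|(\hbar\nabla-iu)Z|^2,\\
f=c|Z|A(1-A^2)+O\big(A(\ve+1-|Z|^2)\big),\qquad f_-\lesssim\ve A .
\end{gather*}
It follows that $\cE\lesssim\ve+I$. By \eqref{eq:MM}, $E\lesssim1$, and by Lemma \ref{lem:static}, $\mathfrak m\lesssim\ve+I$.

If $u=\nabla\phi$ in $\Omega_0$, extend $\phi$ smoothly and take $Z=e^{i\phi/\hbar}$. Then $I\lesssim\ve$.

In general, take a smooth partition $\sum_j\eta_j^2=1$ with bounded overlap. Here $\eta_j$ is supported in a ball of radius $\sqrt\hbar$ about a point $x_j$, and $|\nabla\eta_j|\lesssim\hbar^{-1/2}$. With independent standard complex Gaussians $g_j$, set
\[
v=\sum_jg_j\,\eta_j\,e^{iu(x_j)\cdot x/\hbar},\qquad Z=\frac v{\sqrt{|v|^2+\ve^2}} .
\]
At each point, $v$ is a standard complex Gaussian, and $(\hbar\nabla-iu)v$ is jointly Gaussian with it and has variance $O(\hbar)$. So $(\hbar\nabla-iu)v=\alpha v+v'$, where $v'$ is independent of $v$ and $|\alpha|^2+\mathbb E|v'|^2\lesssim\hbar$. We also have
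\[
|(\hbar\nabla-iu)Z|^2\le\frac{|(\hbar\nabla-iu)v|^2}{|v|^2+\ve^2},\qquad 1-|Z|^2=\frac{\ve^2}{|v|^2+\ve^2},\qquad\mathbb E\frac1{|v|^2+\ve^2}\lesssim|\ln\ve| .
\]
Hence $\mathbb E\,I\lesssim\hbar|\ln\hbar|$, and some realization satisfies this bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM24} H. Abels, J. Fischer and M. Moser, Approximation of classical two-phase flows of viscous incompressible fluids by a Navier--Stokes/Allen--Cahn system, \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{AcFM13} E. Acerbi, N. Fusco and M. Morini, Minimality via second variation for a nonlocal isoperimetric problem, \emph{Comm. Math. Phys.} 322 (2013).

\bibitem{AM09} P. Antonelli and P. Marcati, On the finite energy weak solutions to a system in quantum fluid dynamics, \emph{Comm. Math. Phys.} 287 (2009).

\bibitem{BDDJ05} S. Benzoni-Gavage, R. Danchin, S. Descombes and D. Jamet, Structure of Korteweg models and stability of diffuse interfaces, \emph{Interfaces Free Bound.} 7 (2005).

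\bibitem{Bre00} Y. Brenier, Convergence of the Vlasov--Poisson system to the incompressible Euler equations, \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{Bul02} A. Bulgac, Dilute quantum droplets, \emph{Phys. Rev. Lett.} 89 (2002).

\bibitem{CSWZ} X. Chen, S. Shen, J. Wu and Z. Zhang, The derivation of the compressible Euler equation from quantum many-body dynamics, arXiv preprint (December 2021).

\bibitem{CSZ} X. Chen, S. Shen and Z. Zhang, On the mean-field and semiclassical limit from quantum $N$-body dynamics, arXiv:2304.03447.

\bibitem{ChSZ} J. Chong, S. Shen and Z. Zhang, Derivation of the compressible Euler equations from the dynamics of interacting Bose gas in the hard-core limit regime, arXiv:2409.14812.

\bibitem{CS07} D. Coutand and S. Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, \emph{J. Amer. Math. Soc.} 20 (2007).

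\bibitem{dPJMW} M. del Pino, R. Juneman, M. Musso and J. Wei, On the vortex filament conjecture for the Gross--Pitaevskii equation, arXiv:2609.13078.

\bibitem{DGKR12} W. Dreyer, J. Giesselmann, C. Kraus and C. Rohde, Asymptotic analysis for Korteweg models, \emph{Interfaces Free Bound.} 14 (2012).

\bibitem{FH20} J. Fischer and S. Hensel, Weak-strong uniqueness for the Navier--Stokes equation for two fluids with surface tension, \emph{Arch. Ration. Mech. Anal.} 236 (2020).

\bibitem{FLS20} J. Fischer, T. Laux and T. M. Simon, Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies, \emph{SIAM J. Math. Anal.} 52 (2020).

\bibitem{Gal11} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem{GT17} J. Giesselmann and A. E. Tzavaras, Stability properties of the Euler--Korteweg system with nonmonotone pressures, \emph{Appl. Anal.} 96 (2017).

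\bibitem{HL23} S. Hensel and Y. Liu, The sharp interface limit of a Navier--Stokes/Allen--Cahn system with constant mobility: convergence rates by a relative energy approach, \emph{SIAM J. Math. Anal.} 55 (2023).

\bibitem{Jer11} R. L. Jerrard, Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space, \emph{Anal. PDE} 4 (2011).

\bibitem{JS15} R. L. Jerrard and D. Smets, On the motion of a curve by its binormal curvature, \emph{J. Eur. Math. Soc.} 17 (2015).

\bibitem{JR97} C. Josserand and S. Rica, Coalescence and droplets in the subcritical nonlinear Schr\"odinger equation, \emph{Phys. Rev. Lett.} 78 (1997).

\bibitem{KMT13}  T. K. Karper, A. Mellet and K. Trivisa, Existence of weak solutions to kinetic flocking models, \emph{SIAM J. Math. Anal.} 45 (2013).

\bibitem{LRN20} M. Lewin and S. Rota Nodari, The double-power nonlinear Schr\"odinger equation and its generalizations: uniqueness, non-degeneracy and applications, \emph{Calc. Var. Partial Differential Equations} 59 (2020).

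\bibitem{LZ06} F. Lin and P. Zhang, Semiclassical limit of the Gross--Pitaevskii equation in an exterior domain, \emph{Arch. Ration. Mech. Anal.} 179 (2006).

\bibitem{Mod87} L. Modica, The gradient theory of phase transitions and the minimal interface criterion, \emph{Arch. Ration. Mech. Anal.} 98 (1987).

\bibitem{NMT09} D. Novoa, H. Michinel and D. Tommasini, Pressure, surface tension, and dripping of self-trapped laser beams, \emph{Phys. Rev. Lett.} 103 (2009).

\bibitem{Ser17} S. Serfaty, Mean field limits of the Gross--Pitaevskii and parabolic Ginzburg--Landau equations, \emph{J. Amer. Math. Soc.} 30 (2017).

\bibitem{SZ11} J. Shatah and C. Zeng, Local well-posedness for fluid interface problems, \emph{Arch. Ration. Mech. Anal.} 199 (2011).

\bibitem{Spo80} H. Spohn, Kinetic equations from Hamiltonian dynamics: Markovian limits, \emph{Rev. Modern Phys.} 52 (1980).

\bibitem{TVZ07} T. Tao, M. Visan and X. Zhang, The nonlinear Schr\"odinger equation with combined power-type nonlinearities, \emph{Comm. Partial Differential Equations} 32 (2007).

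\bibitem{TV26} A. Triay and F. L. A. Visconti, Derivation of the 3D quintic Gross--Pitaevskii equation, arXiv:2602.06481.

\bibitem{Zha06} X. Zhang, On the Cauchy problem of 3-D energy-critical Schr\"odinger equations with subcritical perturbations, \emph{J. Differential Equations} 230 (2006).

\end{thebibliography}

\end{document}
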